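# Hypertranscendence of $p$-adic L-functions of elliptic curves, and algebraic independence of $p$-adic Artin L-functions

Claude

*Autonomous unpublished manuscript*

In his address of 1900, Hilbert ([Hil]) observed that the Riemann zeta function satisfies no algebraic differential equation. Ostrowski ([Ost]) proved the same for a large class of Dirichlet series, which includes the L-series of elliptic curves and of number fields. Independence theorems for several complex L-functions followed (see [Vor] and, for Hasse-Weil L-functions, [Yos]). These proofs work with the expansion of the function into a Dirichlet series or an Euler product. A $p$-adic L-function has neither. It is given by its special values, and a differential equation involves derivatives, about whose values we know very little.

In this paper we prove the analogue of Hilbert's theorem for the cyclotomic $p$-adic L-functions of modular forms and of totally real fields. A function is called *differentially algebraic* if it satisfies a nontrivial polynomial differential equation, and *hypertranscendental* otherwise. The prime $p$ is arbitrary.

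We show (Theorem 3.2) that the $p$-adic L-function of a newform on $\Gamma_0(N)$, with $p^2\nmid N$, is hypertranscendental. This covers every elliptic curve over $\mathbb Q$ at every prime of ordinary, supersingular or multiplicative reduction. For totally real fields we prove more (Theorem 4.4 and Corollary 4.5): the $p$-adic L-functions of the irreducible totally even Artin characters of $\mathbb Q$ are algebraically independent over the field of all differentially algebraic functions.

The earlier work in this direction concerns abelian fields, where the underlying measure comes from a rational function. Using Sinnott's proof ([Sin]) of the theorem of Ferrero and Washington ([FW]), Anglès ([Ang]) showed that the Iwasawa power series is not pseudo-rational modulo $p$. Sun ([Sun]) deduced its transcendence from Borel's normality conjecture. Hu and Kim ([HK]) studied differential equations of infinite order for $p$-adic zeta functions of Hurwitz type. For elliptic curves and for non-abelian fields even the vanishing of the $\mu$-invariant is open in general, so reduction modulo $p$ is not available. Our argument stays in characteristic zero.

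We compare two estimates for the rank of a matrix whose entries are products of twisted L-values. A differential equation makes this matrix $p$-adically close to one of small rank, and Liouville's inequality then bounds its true rank (Section 2). This is a form of the determinant method of Bombieri-Pila and Heath-Brown ([BP], [HB]). The lower bound is archimedean. For modular forms (Section 3) we work at the center of the critical strip, where high moments are unknown. A rank inequality for entrywise powers, of the kind used by Alon ([Alo]), lets us manage with the first two moments. These are computed in an Appendix by the method of Rohrlich ([Roh]) and Luo-Ramakrishnan ([LR]). For totally real fields (Section 4) we work in the region of absolute convergence, and the rank can be determined exactly.

We do not treat differential relations among several L-functions, nor algebraic relations among the $p$-adic L-functions of several elliptic curves.

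## 1. Preliminaries on characters and differential fields

We fix embeddings of $\overline{\mathbb Q}$ into $\mathbb C$ and $\mathbb C_p$, and normalize $|p|_p=p^{-1}$. Put $(\mathbf p,w)=(p,p-1)$ for odd $p$ and $(\mathbf p,w)=(4,2)$ for $p=2$. Let $\gamma=1+\mathbf p$. We write $a\in\mathbb Z_p^\times$ as
$$a=\omega(a)\langle a\rangle,\qquad \omega(a)^w=1,\qquad \langle a\rangle=\gamma^{\operatorname{ind}a}.$$
A $p$-power root of unity $\zeta$ defines an even Dirichlet character $\chi_\zeta(a)=\zeta^{\operatorname{ind}a}$, which we take to be zero on multiples of $p$.

For $n\ge1$ let $Z_n$ be the set of primitive $p^n$-th roots of unity. The characters $\chi_\zeta$ with $\zeta\in Z_n$ have conductor $q=\mathbf pp^n$. If $k<n$ then $Z_n$ is stable under multiplication by $\mu_{p^k}$. The symbol $\mathbf E$ denotes the mean over a finite set, and $\mathbf E_\zeta$ the mean over $Z_n$.

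**Lemma 1.1:** *Let $a,b$ be positive integers prime to $p$.*

*i. We have $\mathbf E_\zeta\,\chi_\zeta(a)\bar\chi_\zeta(b)=0$ unless $\operatorname{ind}a\equiv\operatorname{ind}b\pmod{p^{n-1}}$. For given $b$ this congruence confines $a$ to $w$ classes modulo $q/p$.*

*ii. If $a\ne b$ and $\operatorname{ind}a\equiv\operatorname{ind}b\pmod{p^j}$, then $\max(a,b)^w>p^{j+1}$.*

Proof: The first assertion is the evaluation of a Ramanujan sum. For the second, note that $a^w\equiv b^w\pmod{p^{j+1}}$. ∎

Given functions $A=(A_1,\dots,A_u)$ on $Z_n$, a subset $\Xi\subseteq\mu_{p^k}$ with $k<n$, and $d\ge1$, we define $R_n(A;\Xi,d)$ to be the rank of the matrix
$$\Big(\prod_{i=1}^u\prod_{t=1}^d A_i(\zeta\xi_{it})\Big).\tag{$*$}$$
Its rows are indexed by $\zeta\in Z_n$ and its columns by $(\xi_{it})\in\Xi^{ud}$. If the $A_i$ take algebraic values, this rank may be computed in $\mathbb C$ or in $\mathbb C_p$.

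A nowhere vanishing function $W$, defined on $Z_n$ for all large $n$, is called a *Gauss factor* if it has the following property: for all large $k$, all $n\ge3k$ and all $\zeta\in Z_n$, the map $\xi\mapsto W(\zeta\xi)/W(\zeta)$ is a character of $\mu_{p^k}$. Examples come from the following standard fact about local constants ([De1] Lemme 4.16).

(G) *Let $\psi$ be a character of the multiplicative group of a $p$-adic field, with conductor exponent at least $2b\ge2$. There is an element $c$ such that $\varepsilon(\psi\psi')=\psi'(c)\varepsilon(\psi)$ for all characters $\psi'$ with conductor exponent at most $b$.*

In particular, if $\eta$ is a power of $\omega$, then the Gauss sum $\tau(\bar\eta\bar\chi_\zeta)$ and its inverse are Gauss factors.

**Lemma 1.2:** *Suppose that $A_i=W_iL_i$ with Gauss factors $W_i$. For large $k$ and $n\ge3k$ we have*
$$R_n(L;\Xi,d)\le p^{ku}R_n(A;\Xi,d).$$

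Proof: Sort the $\zeta$ into at most $p^{ku}$ classes according to the $u$ characters of $\mu_{p^k}$ which they define. On the rows of one class, the two matrices $(*)$ differ by nonzero row and column factors. ∎

An element $c$ of a differential field of characteristic zero, with derivation $D$, is differentially algebraic exactly when $\mathbb Q(c,Dc,D^2c,\dots)$ has finite transcendence degree. Such elements form a differential subfield containing the constants. A solution of a nontrivial polynomial differential equation with coefficients in this subfield again belongs to it.

We give $\mathbb C_p((T))$ the derivation $D=(1+T)\,d/dT$. The substitution $T=\gamma^{\pm(s-s_0)}-1$ identifies this field with $\mathbb C_p((s-s_0))$, and $D$ with a constant multiple of $d/ds$. We may therefore use either variable. The next two lemmas are standard in differential algebra.

**Lemma 1.3:** *Let $c_1,\dots,c_t$ be differentially algebraic. There are $r$ and $C$ such that, for all $d,J\ge1$, the products of at most $d$ factors $D^jc_i$ with $j<J$ span a $\mathbb Q$-vector space of dimension at most $(CdJ)^r$.*

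Proof: For $c=c_i$ choose a nonzero relation $P(c,\dots,D^ec)=0$ over $\mathbb Q$, with $e$ minimal and then with minimal degree in the last variable. The partial derivative of $P$ in that variable has a nonzero value $P'$. Differentiating the relation shows that $\mathbb Q[c,\dots,D^ec,1/P']$ is stable under $D$.

Hence there is a $D$-stable ring $\mathbb Q[y_1,\dots,y_r]$ with all the $c_i$ among its generators. An application of $D$ raises the degree in the $y$'s by a bounded amount. The products in question are therefore polynomials of degree $O(dJ)$ in $y_1,\dots,y_r$. ∎

**Lemma 1.4:** *Let $y_1,\dots,y_t$ lie in a differential field $\mathcal M$ of characteristic zero. If they are linearly dependent over the differentially algebraic elements of some differential extension field, then they are linearly dependent over those of $\mathcal M$.*

Proof: Among all extensions $\mathcal M'$ and all such relations $\sum c_iy_i=0$, choose one with the fewest nonzero terms. Scale it so that one coefficient is $1$.

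The differential ring $\mathcal M'\otimes_{\mathcal M}\mathcal M'$ is reduced. Each minimal prime $\mathfrak p$ is stable under $D$: if $x\in\mathfrak p$, then $xz=0$ for some $z\notin\mathfrak p$, and so $z\,Dx=-x\,Dz\in\mathfrak p$. In the fraction field of the quotient by $\mathfrak p$, the elements $c_i\otimes1-1\otimes c_i$ are differentially algebraic and give a shorter relation. They must therefore vanish there. This holds for every $\mathfrak p$, so $c_i\otimes1=1\otimes c_i$, which means that $c_i\in\mathcal M$. ∎

## 2. An upper bound for the rank

A function $A$, defined on $Z_n$ for all large $n$, is called *arithmetic* if there are a number field $K$ and a constant $C_0$ with the following property: for $\zeta\in Z_n$, the value $A(\zeta)$ is an algebraic integer of $K(\mu_{p^n})$ whose complex conjugates all have absolute value at most $p^{C_0n}$.

A power series $F=\sum a_iT^i\in\mathbb C_p[[T]]$ is called *tempered* if $|a_i|_p\ll(1+i)^h$ for some $h\ge0$.

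**Lemma 2.1:** *Let $K$ have degree $g$, and let $H,\rho\ge1$ with $\rho$ an integer. Let $M$ be a matrix with at most $p^n$ rows, whose entries are integers of $K(\mu_{p^n})$ with all conjugates bounded by $H$. Suppose there is a matrix $M_0$ over $\mathbb C_p$ of rank at most $\rho$ such that every entry of $M-M_0$ has $p$-adic absolute value less than $(p^nH)^{-2g}$. Then $M$ has rank less than $2\rho$.*

Proof: Let $\Delta$ be a minor of size $2\rho$, so that $2\rho\le p^n$. Its conjugates are bounded by $H'=(p^nH)^{2\rho}$.

Write each column as a column of $M_0$ plus a column of $M-M_0$, and expand. The entries of $M_0$ are $p$-adically integral, and a nonzero term contains at least $\rho$ columns of $M-M_0$. Hence $|\Delta|_p<H'^{-g}$.

The field $K(\mu_{p^n})$ has degree at most $g\varphi(p^n)$, and its local degrees above $p$ are at least $\varphi(p^n)$. If $\Delta\ne0$, its norm $N\Delta$ is a nonzero rational integer, and
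$$|\Delta|_p^{\varphi(p^n)}\ \ge\ |N\Delta|_p\ \ge\ |N\Delta|^{-1}\ \ge\ H'^{-g\varphi(p^n)}.$$
This is a contradiction. ∎

**Proposition 2.2:** *Let $F$ be tempered and differentially algebraic. Suppose that there are constants $c_n$ with $|c_n|_p\le1$ such that $A(\zeta)=c_nF(\zeta-1)$, for $\zeta\in Z_n$, is arithmetic. Then there is an integer $r$, independent of $d$, such that*
$$R_n(A;\mu_{p^k},d)\ll_d(np^k)^r$$
*for all large $n$ and all $k<n$.*

Proof: Put $F_j=\binom DjF=(1+T)^jF^{(j)}/j!$. For $\zeta\in Z_n$ and $\xi\in\mu_{p^k}$, Taylor's formula gives
$$F(\zeta\xi-1)=\sum_{j\ge0}(\xi-1)^jF_j(\zeta-1).$$
We have $|\zeta-1|_p\le p^{-1/p^n}$ and $|\xi-1|_p\le p^{-1/p^k}$. Moreover $\sup_i(1+i)^hp^{-i/x}\ll x^h$ for $x\ge1$. It follows that
$$|F_j(\zeta-1)|_p\ll\sup_i\,(1+i+j)^hp^{-i/p^n}\ll(1+j)^hp^{nh}.$$

Let $B$ be a positive integer, let $J=2Bnp^k$, and set
$$G_\xi=\sum_{j<J}(\xi-1)^jF_j.$$
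For $j\ge J$ we have $(1+j)^hp^{-j/p^k}\ll p^{kh-Bn}$, with a constant independent of $B$. So for large $B$
$$|A(\zeta\xi)-c_nG_\xi(\zeta-1)|_p\le p^{-Bn/2}.$$
The values of $A$ are integral. Hence the matrix $(*)$ is within $p^{-Bn/2}$ of the matrix $M_0$ with entries $c_n^d\,(G_{\xi_1}\cdots G_{\xi_d})(\zeta-1)$.

By Lemma 1.3 the series $G_{\xi_1}\cdots G_{\xi_d}$ span a $\mathbb C_p$-vector space of dimension at most $(CdJ)^r$, and this bounds the rank of $M_0$. Now choose $B>4g(1+dC_0)$ and apply Lemma 2.1 with $H=p^{dC_0n}$. ∎

## 3. Modular forms

We begin with a lower bound for ranks which needs only two moments.

**Lemma 3.1:** *Let $d\ge2$ and $Y^{dw}\le p^n$. Let $\mathcal P$ be a nonempty set of primes $l\le Y$ different from $p$. Let $X_l:Z_n\to\mathbb C$, for $l\in\mathcal P$, be functions such that*
$$\big|\mathbf E_l\mathbf E_\zeta\,X_l(\zeta)\chi_\zeta(l)\big|\ge\tfrac12\qquad\text{and}\qquad\mathbf E_l\mathbf E_\zeta\,|X_l(\zeta)|^2\le B.$$
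*Then the products of $d$ of the $X_l$ span a space of dimension at least $\frac1{d!}\big(|\mathcal P|/4B\big)^d$.*

Proof: Put
$$\Theta(\zeta,\zeta')=\mathbf E_l\,X_l(\zeta)\chi_{\zeta'}(l),\qquad\nu(\zeta)^2=\mathbf E_l\,|X_l(\zeta)|^2.$$
Choose $e(\zeta)$ of absolute value one such that $t(\zeta)=e(\zeta)\Theta(\zeta,\zeta)/\nu(\zeta)$ is nonnegative. Consider the square matrix
$$Q(\zeta,\zeta')=\big(e(\zeta)\,\Theta(\zeta,\zeta')/\nu(\zeta)\big)^d.$$
If $\nu(\zeta)=0$, we let $t(\zeta)$ and the corresponding row be zero. Up to row factors, the columns of $Q$ lie in the space in question. It suffices to bound the rank of $Q$.

By Lemma 1.1, the functions $\zeta'\mapsto\chi_{\zeta'}(a)$ with $a\le Y^d$ prime to $p$ are orthonormal. Expanding the $d$-th power and using unique factorization, we get for every $\zeta$
$$\mathbf E_{\zeta'}|Q(\zeta,\zeta')|^2\le d!\,|\mathcal P|^{-d}.$$
On the diagonal we have $\frac12\le\mathbf E_\zeta\,t\nu\le(B\,\mathbf E_\zeta\,t^2)^{1/2}$. Hence $\mathbf E_\zeta\,t^d\ge(4B)^{-d/2}$. The claim now follows from the inequality
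$$|\operatorname{tr}Q|^2\le\operatorname{rank}(Q)\sum_{\zeta,\zeta'}|Q(\zeta,\zeta')|^2,$$
which is Cauchy-Schwarz for the singular values of $Q$. ∎

Let $f=\sum a_me^{2\pi imz}$ be a normalized newform of weight $\kappa=2j+2\ge2$ on $\Gamma_0(N)$, with $p^2\nmid N$. If $p\nmid N$, let $\alpha$ be a root of $X^2-a_pX+p^{\kappa-1}$ of valuation less than $\kappa-1$. If $p\mid N$, let $\alpha=a_p$.

We recall the construction of [AV] and [Vis], as presented in [MTT] Chap. I. There is a distribution $\mu$ of finite order on $\mathbb Z_p^\times$ such that, for every primitive character $\chi$ of conductor $q=p^v>1$,
$$\alpha^v\int\chi(x)x^j\,d\mu\ =\sum_{a\bmod q}\chi(a)\,\sigma^\pm(a,q)\ =\ c^\pm\,\frac{q^{j+1}}{\tau(\bar\chi)}\,L(f,\bar\chi,\kappa/2).\tag{1}$$
The sign depends only on the parity of $\chi$, and the $c^\pm$ are nonzero constants. The numbers $\sigma^\pm(a,q)$ are the plus and minus parts of the modular symbol
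$$2\pi i\int_\infty^{-a/q}f(z)(qz+a)^j\,dz,$$
divided by periods.

The periods can be chosen so that the two parts of each of the finitely many Manin symbols of $f$ become integers of a fixed number field ([Shi]). For $|a|\le q$, the continued fraction of $a/q$ expresses the above symbol through Manin symbols, with integer coefficients of size $q^{O(1)}$. Hence $\sigma^\pm(a,q)$ is an integer of that field, and all its conjugates are $q^{O(1)}$.

The branches of the $p$-adic L-function are
$$L_p(f,\alpha,\omega^i,s)=\int\omega^i(x)\langle x\rangle^{s-1}d\mu.$$

**Theorem 3.2:** *Every branch $L_p(f,\alpha,\omega^i,s)$ is hypertranscendental. In particular this holds for the $p$-adic L-functions of an elliptic curve over $\mathbb Q$ with good or multiplicative reduction at $p$.*

Proof: Put $\eta=\omega^{i-j}$ and
$$F(T)=\int\eta(x)\,x^j(1+T)^{\operatorname{ind}x}\,d\mu.$$
This series is tempered because $\mu$ has finite order, and $L_p(f,\alpha,\omega^i,s)=F(\gamma^{s-j-1}-1)$. For $\zeta\in Z_n$ and $q=\mathbf pp^n=p^v$ set
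$$A(\zeta)=\alpha^vF(\zeta-1),\qquad L(\zeta)=L(f,\bar\eta\bar\chi_\zeta,\kappa/2).$$
By (1), the function $A$ is arithmetic, and $A=WL$ with a Gauss factor $W$.

Suppose that $F$ is differentially algebraic, and let $r$ be as in Proposition 2.2. Fix $d=w(r+1)+1$. For a large integer $y$ put
$$Y=p^y,\qquad k=wy,\qquad n=3dk.$$
Implied constants below are independent of $y$. Proposition 2.2 and Lemma 1.2 give
$$R_n(L;\mu_{p^k},d)\ll p^k(np^k)^r\ll y^r\,Y^{d-1}.\tag{2}$$

Put $\lambda(m)=a_m/m^{(\kappa-1)/2}$ and $b(m)=\lambda(m)\bar\eta(m)/\sqrt m$. For primes $l$ we have $|\lambda(l)|\le2$ ([De2]). The simple pole of the Rankin-Selberg L-function gives $\sum_l\lambda(l)^2l^{-s}\sim\sum_ll^{-s}$ as $s\to1^+$. So the primes with $|\lambda(l)|\ge\frac12$ have a divergent sum of reciprocals. Let $\mathcal P$ be the set of those among them with $l\le Y$ and $l\ne p$. Then $|\mathcal P|\ge Y/y^2$ for infinitely many $y$, and we consider only these $y$.

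For $l\in\mathcal P$ we have $|b(l)|^{-2}\le4Y$. Define
$$X_l(\zeta)=b(l)^{-1}\,\mathbf E_{\xi\in\mu_{p^k}}\,\chi_\xi(l)L(\zeta\xi).$$
Part (b) of the Proposition in the Appendix gives
$$\mathbf E_\zeta\,X_l(\zeta)\chi_\zeta(l)=b(l)^{-1}\,\mathbf E_\zeta\,L(\zeta)\chi_\zeta(l)=1+O(Y^{1/2-d}).$$
By Lemma 1.1.ii, the characters $\xi\mapsto\chi_\xi(l)$ of $\mu_{p^k}$, for $l\in\mathcal P$, are distinct. Bessel's inequality gives
$$\sum_{l\in\mathcal P}|b(l)X_l(\zeta)|^2\le\mathbf E_\xi|L(\zeta\xi)|^2.$$
By part (a) of the same Proposition it follows that
$$\mathbf E_l\mathbf E_\zeta|X_l(\zeta)|^2\ll Yn^2/|\mathcal P|\ll y^4.$$

Since $Y^{dw}=p^{dk}\le p^n$, Lemma 3.1 applies. The products of $d$ of the $X_l$ lie in the column space of the matrix $(*)$ for $L$. We obtain
$$R_n(L;\mu_{p^k},d)\gg y^{-6d}\,Y^d.$$
For large $y$ this contradicts (2). ∎

**Remark:** We have used only that $F$ is tempered and that its values at the points $\zeta-1$ are given by (1). The theorem therefore holds for every tempered series with these values. It also holds when $\alpha$ has valuation $\kappa-1$, for any distribution of finite order satisfying (1).

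## 4. Totally real fields

Let $\mathbf F$ be a totally real number field and $\theta$ a totally even Hecke character of $\mathbf F$ of finite order. Let $\rho$ be the character of $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ induced from $\theta$. Dirichlet characters are viewed as characters of $\mathbf F$ through the norm. Fix a prime ideal $\mathfrak c$ which is prime to $p$ and to the conductor of $\theta$. We need two results of Deligne-Ribet and Cassou-Noguès ([DR], [Cas]).

1) There is a series $F\in o[[T]]$, where $o$ is the ring of integers of a finite extension of $\mathbb Q_p$, such that for all $p$-power roots of unity $\zeta$
$$F(\zeta\gamma^{-s-1}-1)=\big(1-\theta\chi_\zeta(\mathfrak c)\langle N\mathfrak c\rangle^{1-s}\big)\,L_p(s,\theta\chi_\zeta).$$
The value $L_p(-1,\theta\chi_\zeta)$ is $L(-1,\theta\omega^{-2}\chi_\zeta)$ with the Euler factors above $p$ removed.

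2) Let $\psi$ be a character of $\mathbf F$ of finite order and $\mathfrak a$ a prime ideal not dividing its conductor. Then $(1-\psi(\mathfrak a)N\mathfrak a^2)L(-1,\psi)$ is integral at all primes not dividing $N\mathfrak a$.

For a prime $l\ne p$ put
$$Q_l(x)=\prod_{\mathfrak l\mid l,\ \mathfrak l\ne\mathfrak c}\Big(1-\bar\theta\omega^2(\mathfrak l)\,N\mathfrak l^{-2}\,x^{\deg\mathfrak l}\Big),$$
and define
$$L(\zeta)=\prod_{l\ne p}Q_l(\bar\chi_\zeta(l))^{-1}=\sum_{p\nmid m}b(m)\bar\chi_\zeta(m).$$
Then $\sum|b(m)|m^{1/2}<\infty$, and $b(l)=\bar\rho(\mathrm{Frob}_l)\,\omega^2(l)\,l^{-2}$ for almost all $l$.

**Lemma 4.1:** *The function $A(\zeta)=F(\zeta-1)$ is arithmetic, and $A=WL$ with a Gauss factor $W$.*

Proof: Put $\psi=\theta\omega^{-2}\chi_\zeta$ with $\zeta\in Z_n$. At a place $v\mid p$, the local norm maps $1+p^ao_v$ onto a subgroup of bounded index in $1+p^a\mathbb Z_p$. Hence $\psi$ has conductor exponent $e_vn+O(1)$ at $v$, where $e_v$ is the ramification index. For $\xi\in\mu_{p^k}$, the character $\chi_\xi$ has conductor exponent at most $e_vk+O(1)$.

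For large $n$ there are thus no Euler factors above $p$, and the functional equation gives
$$A(\zeta)=(1-\psi(\mathfrak c)N\mathfrak c^2)\,L(-1,\psi)=c\,\psi(\mathfrak c)\,N\mathfrak f_\psi^{3/2}\,\varepsilon(\psi)\,L(\zeta).$$
Here $c\ne0$ is a constant, $\mathfrak f_\psi$ is the conductor and $\varepsilon(\psi)$ is the root number.

Let $k$ be large and $n\ge3k$. Replacing $\zeta$ by $\zeta\xi$ does not change $\mathfrak f_\psi$. It multiplies each local root number by a character of $\xi$. Above $p$ this is (G), at the other finite places it is the formula for unramified twists, and at infinity nothing changes. So $A/L$ is a Gauss factor.

By the Siegel-Klingen theorem, $A(\zeta)$ lies in the field of values of $\psi$, and its conjugates are obtained by conjugating $\psi$. The functional equation bounds them by $p^{O(n)}$.

By 2), the number $A(\zeta)$ is integral away from the residue characteristic $l_0$ of $\mathfrak c$. Choose a prime ideal $\mathfrak a$ prime to $pl_0$ and to the conductor of $\theta$. The order of $\chi_\zeta(\mathfrak a)$ is a power of $p$ which tends to infinity with $n$, and it is preserved under reduction at primes above $l_0$. So for large $n$ the number $1-\psi(\mathfrak a)N\mathfrak a^2$ is a unit above $l_0$. A second application of 2) shows that $A(\zeta)$ is integral there as well. ∎

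Now consider $u$ pairs $(\mathbf F_i,\theta_i)$, with associated objects $\rho_i,F_i,A_i,L_i,Q_{i,l},b_i$. We assume that $\rho_1,\dots,\rho_u$ are linearly independent.

Let $\mathbf M/\mathbb Q$ be a finite Galois extension through whose group all the $\rho_i$ factor. Let $\mu_{p^{k_1}}$ be the group of those $\xi$ for which $\chi_\xi$ factors through $\operatorname{Gal}(\mathbf M/\mathbb Q)$. For $k\ge k_1$ let $\Xi$ be a set of representatives of $\mu_{p^k}/\mu_{p^{k_1}}$, and put $S=|\Xi|$.

The $\chi_\xi$ with $\xi\in\Xi$ restrict to distinct characters of $\operatorname{Gal}(\overline{\mathbb Q}/\mathbf M)$. It follows that the $uS$ functions $\rho_i\chi_\xi$ are linearly independent.

**Proposition 4.2:** *For fixed $k$ there is an integer $C_1$ such that, for all $d\ge1$ and $n\ge C_1d$,*
$$R_n(L;\Xi,d)=\binom{d+S-1}{d}^u.$$

Proof: The right hand side counts the monomials which occur in $(*)$. So it suffices to prove the following: if $P$ is a nonzero polynomial in $uS$ variables of degree at most $ud$, then the function
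$$P\big((L_i(\zeta\xi))_{i,\xi}\big)=\sum_m\beta(m)\bar\chi_\zeta(m)$$
does not vanish identically on $Z_n$. Here $\beta$ is obtained by multiplying out the Dirichlet series. We scale $P$ so that its largest coefficient has absolute value one. The letter $C$ denotes constants which are independent of $d$ and $P$. We have
$$\sum_m|\beta(m)|m^{1/2}\le C^d.$$

By Chebotarev's theorem there are primes $l_1,\dots,l_{uS}$ for which the square matrix $(b_i(l_t)\bar\chi_\xi(l_t))$ is invertible. Consider the rational map $\Psi$ with components
$$\Psi_{i,\xi}(x)=\prod_tQ_{i,l_t}\big(\bar\chi_\xi(l_t)\,x_t\big)^{-1}.$$
It is regular on the closed unit polydisk, and its Jacobian at $0$ is the above matrix. So its image contains an open set. By Cauchy's inequalities, the maximum of $|P\circ\Psi|$ on the polydisk is at least $C^{-d}$.

Let $Q$ be the product of the denominators of all the $\Psi_{i,\xi}$. It has no zero on the closed polydisk. Hence $Q^{ud}\cdot(P\circ\Psi)$ is a polynomial of degree at most $Cd$ with a coefficient of absolute value at least $C^{-d}$. The absolute values of the coefficients of $Q^{ud}$ have sum at most $C^d$. Therefore $P\circ\Psi$ has a Taylor coefficient of absolute value at least $C^{-d}$, belonging to a monomial $\prod x_t^{e_t}$ of degree at most $Cd$.

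This coefficient is $\beta(m_0)$, where $m_0=\prod l_t^{e_t}\le C^d$. If $p^n\ge m_0^w$, Lemma 1.1 gives
$$\Big|\,\mathbf E_\zeta\,\chi_\zeta(m_0)\sum_m\beta(m)\bar\chi_\zeta(m)-\beta(m_0)\Big|\le\sum_{m>p^{n/w}}|\beta(m)|\le C^dp^{-n/2w}.$$
So the mean is nonzero once $n/d$ is large enough. ∎

We enlarge $o$ so that all the $F_i$ lie in $o[[T]]$, and we let $\mathcal M$ be the fraction field of this ring.

**Proposition 4.3:** *Suppose that $F_1,\dots,F_u$ are algebraically dependent over the field of differentially algebraic elements of $\mathcal M$. Then there is an $r$, independent of $k$, such that for fixed $k$ and $C_1$, and for $n=C_1d$ with $d\to\infty$,*
$$R_n(A;\Xi,d)\ll d^{(u-1)S+3r}.$$

Proof: Take a relation of total degree $e\ge1$. Put $G_u=F_u$ and $G_i=F_i-t_iF_u$ for $i<u$. For suitable integers $t_i$ the relation takes the form
$$G_u^e=\sum_{\mathbf a}c_{\mathbf a}\,G_1^{a_1}\cdots G_u^{a_u},\qquad a_1+\dots+a_u\le e,\quad a_u<e,\tag{3}$$
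with differentially algebraic $c_{\mathbf a}\in\mathcal M$. Let $r$ be the exponent which Lemma 1.3 attaches to the $c_{\mathbf a}$. Now fix $k$ and adjoin $\mu_{p^k}$ to $o$. This does not change $r$.

The Gauss norm $\|\ \|$ of $o[[T]]$ extends multiplicatively to $\mathcal M$. Its valuation ring $\mathcal V$ is the localization of $o[[T]]$ at the elements of norm one. For $\xi\in\mu_{p^k}$, the formula $c^\xi(T)=c(\xi(1+T)-1)$ defines an isometric automorphism of $\mathcal M$. We claim that
$$\Big\|c^\xi-\sum_{j<J}(\xi-1)^j\binom Djc\,\Big\|\le|\xi-1|_p^J\,\|c\|\qquad\text{for }c\in\mathcal M.\tag{4}$$

To see this, consider the ring homomorphism $c\mapsto\sum_jX^j\binom Djc$ from $\mathcal M$ to $\mathcal M[[X]]$. It maps $o[[T]]$ into $\mathcal V[[X]]$, and it maps series of norm one to units of $\mathcal V[[X]]$. So it maps $\mathcal V$ into $\mathcal V[[X]]$. Setting $X=\xi-1$ gives a homomorphism $\mathcal V\to\mathcal V/(\xi-1)^J\mathcal V$. By Taylor's formula this agrees with $c\mapsto c^\xi$ on $o[[T]]$, hence on $\mathcal V$. Scaling by constants proves (4).

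The columns of $(*)$ are the values, at the points $\zeta-1$, of the products $\Pi=\prod_{i,t}F_i^{\xi_{it}}$. Express such a product in the $G_i^\xi$, and reduce it by the translates of (3) under $\xi\in\Xi$. Each step lowers the degree in one $G_u^\xi$ and does not raise the total degree. Thus $\Pi$ is a $\mathbb Z$-linear combination of terms $\Pi'\Pi''$ of the following kind:

- $\Pi'$ is a monomial of degree at most $ud$ in the $G_i^\xi$, in which every $G_u^\xi$ has exponent less than $e$;
- $\Pi''$ is a product of at most $ud$ factors $c_{\mathbf a}^\xi$.

There are $O(d^{(u-1)S})$ monomials $\Pi'$, and each has norm at most one. Replace every $c_{\mathbf a}^\xi$ by its truncation in (4). By Lemma 1.3, all the $\Pi$ then lie within $\delta=C^dp^{-J/p^k}$ of a single $o[1/p]$-subspace $U\subseteq\mathcal M$ with
$$\dim U\ll d^{(u-1)S}(dJ)^r.$$

Let $U'$ be the span of the $\Pi$. Its unit ball is a saturated submodule of the unit ball of $U+U'$, hence a direct summand. So there is a projection $U+U'\to U'$ of norm at most one. Replacing $U$ by its image, we may assume that $U\subseteq o[[T]][1/p]$. On this ring, evaluation at $\zeta-1$ has norm at most one. The matrix $(*)$ is therefore within $\delta$ of a matrix of rank at most $\dim U$.

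Its entries have conjugates bounded by $H=p^{C_0nud}=p^{O(d^2)}$. If $J$ is a large enough constant multiple of $d^2$, then $\delta<(p^nH)^{-2g}$. Lemma 2.1 now gives the assertion. ∎

Fix $s_0\in\mathbb Z_p$, and let $\mathcal D$ be the field of differentially algebraic elements of $\mathbb C_p((s-s_0))$.

**Theorem 4.4:** *If the induced characters $\rho_1,\dots,\rho_u$ are linearly independent, then $L_p(s,\theta_1),\dots,L_p(s,\theta_u)$ are algebraically independent over $\mathcal D$. In particular, the $p$-adic zeta function of every totally real field is hypertranscendental.*

Proof: The substitution $T=\gamma^{-s-1}-1$ makes $\mathbb C_p((s-s_0))$, with its derivation rescaled, a differential extension of $\mathcal M$. By 1), the series $F_i$ differs from $L_p(s,\theta_i)$ by a nonzero factor in $\mathcal D$.

Suppose that there is an algebraic relation over $\mathcal D$. Lemma 1.4, applied to the monomials in the $F_i$, shows that the hypothesis of Proposition 4.3 holds. Fix a large $k$ with $S>u+3r$, take $C_1$ from Proposition 4.2, and put $n=C_1d$. As $d\to\infty$, Lemma 1.2 and the two propositions give
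$$d^{u(S-1)}\ll R_n(L;\Xi,d)\le p^{ku}R_n(A;\Xi,d)\ll d^{(u-1)S+3r}.$$
This forces $S\le u+3r$, a contradiction. ∎

The $p$-adic L-function $L_p(s,\rho)$ of an Artin character $\rho$ of a totally real Galois extension of $\mathbb Q$ is defined by Brauer induction ([Gre]). It is multiplicative in $\rho$ and invariant under induction.

**Corollary 4.5:** *As $\rho$ runs through the irreducible totally even Artin characters of $\mathbb Q$, the functions $L_p(s,\rho)$ are algebraically independent over $\mathcal D$.*

Proof: Let $G$ be the group of a finite totally real Galois extension of $\mathbb Q$, and let $u$ be its number of irreducible characters. By Brauer's theorem $G$ has $u$ linearly independent monomial characters. Their $p$-adic L-functions are algebraically independent over $\mathcal D$ by the theorem. They lie in the field generated by the $u$ functions $L_p(s,\rho)$, so these are algebraically independent as well. ∎

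## Appendix. Moments of twisted central values

In the proof of Theorem 3.2 we needed two estimates for $L(\zeta)=L(f,\psi,\kappa/2)$, where $\psi=\bar\eta\bar\chi_\zeta$ and $\zeta\in Z_n$. The arguments are well known (compare [Roh], [LR]). We include them because we need uniformity in $l$. The character $\psi$ is primitive modulo $q=\mathbf pp^n$. Implied constants depend only on $f$ and $p$, and on $\epsilon$ where it occurs.

**Proposition:** *a. We have $\mathbf E_\zeta|L(\zeta)|^2\ll n^2$.*

*b. For every prime $l\ne p$ with $l^w\le p^n$ we have*
$$\mathbf E_\zeta\,L(\zeta)\chi_\zeta(l)=b(l)+O(p^{-n/3w}).$$

Proof: For $a$ prime to $p$ put
$$I(a)=\int_0^\infty f(a/q+iy)\,y^{\kappa/2}\,\frac{dy}y.$$
The form $f$ has only finitely many translates under $\mathrm{SL}_2(\mathbb Z)$, and they are cusp forms. So there is a $c>0$ such that
$$(\operatorname{Im}z)^{\kappa/2}|f(z)|\ll e^{-c\operatorname{Im}gz}\qquad\text{for all }g\in\mathrm{SL}_2(\mathbb Z).$$
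We apply this to $g=1$ and to a matrix with bottom row $(q,-a)$. For the latter, $\operatorname{Im}g(a/q+iy)=1/q^2y$. It follows that $I(a)\ll\log q$.

Up to a fixed nonzero constant, $\tau(\bar\psi)L(\zeta)$ equals $\sum_a\bar\psi(a)I(a)$. Parseval's identity on $(\mathbb Z/q\mathbb Z)^\times$ gives $q\sum_\zeta|L(\zeta)|^2\ll q^2\log^2q$. Since $|Z_n|\gg q$, this proves (a).

For (b), let $N'$ be the prime-to-$p$ part of $N$. The twist of $f$ by $\psi$ has conductor $N'q^2$ and root number $\varepsilon(\psi)=\pm\psi(N')\tau(\psi)^2/q$, with a sign independent of $\zeta$ ([MTT] I.17). Splitting the Mellin integral gives, for any $X>0$,
$$L(\zeta)=\sum_m\frac{\lambda(m)\psi(m)}{\sqrt m}\,V\Big(\frac mX\Big)+\varepsilon(\psi)\sum_m\frac{\lambda(m)\bar\psi(m)}{\sqrt m}\,V\Big(\frac{mX}{N'q^2}\Big),$$
where
$$V(x)=\Gamma(\kappa/2)^{-1}\int_{2\pi x}^\infty e^{-t}t^{\kappa/2-1}dt.$$
We have $V(x)=1+O(x)$ and $V(x)\ll e^{-x}$, and $\lambda(m)\ll m^\epsilon$ by [De2]. Take $X=q^{3/2}$, multiply by $\chi_\zeta(l)$, and average over $\zeta$.

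In the first sum the term $m=l$ gives $b(l)+O(q^{-1})$. By Lemma 1.1, every other $m$ which contributes exceeds $p^{n/w}$ and lies in one of $w$ classes modulo $q/p$. These terms add up to
$$O\big(q^\epsilon(q^{-1/2w}+X^{1/2}q^{-1})\big).$$

For the second sum we use the identity
$$\tau(\psi)^2=\sum_{c\in(\mathbb Z/q\mathbb Z)^\times}\psi(c)\,S(1,c;q).$$
The Kloosterman sums $S(1,c;q)$ are $O(q^{1/2})$ ([IK] Corollary 11.12). For each $m$, the average over $\zeta$ leaves at most $wp$ values of $c$. Hence
$$\mathbf E_\zeta\,\varepsilon(\psi)\bar\psi(m)\chi_\zeta(l)\ll q^{-1/2},$$
and the second sum contributes $O(q^{-1/2+\epsilon}(q^2/X)^{1/2})=O(q^{-1/4+\epsilon})$. Since $w\ge2$, all the errors are $O(p^{-n/3w})$. ∎

## References

[Alo] Alon, N.: Perturbed identity matrices have high rank: proof and applications. Combin. Probab. Comput. 18, 3-15 (2009)

[AV] Amice, Y., Vélu, J.: Distributions $p$-adiques associées aux séries de Hecke. Astérisque 24-25, 119-131 (1975)

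[Ang] Anglès, B.: On the $p$-adic Leopoldt transform of a power series. Acta Arith. 134, 349-367 (2008)

[BP] Bombieri, E., Pila, J.: The number of integral points on arcs and ovals. Duke Math. J. 59, 337-357 (1989)

[Cas] Cassou-Noguès, P.: Valeurs aux entiers négatifs des fonctions zêta et fonctions zêta $p$-adiques. Invent. math. 51, 29-59 (1979)

[De1] Deligne, P.: Les constantes des équations fonctionnelles des fonctions L. In Modular Functions of One Variable II, Lect. Notes Math. 349, pp. 501-597. Springer 1973

[De2] Deligne, P.: La conjecture de Weil I. Publ. Math. IHES 43, 273-307 (1974)

[DR] Deligne, P., Ribet, K.: Values of abelian L-functions at negative integers over totally real fields. Invent. math. 59, 227-286 (1980)

[FW] Ferrero, B., Washington, L.: The Iwasawa invariant $\mu_p$ vanishes for abelian number fields. Ann. Math. 109, 377-395 (1979)

[Gre] Greenberg, R.: On $p$-adic Artin L-functions. Nagoya Math. J. 89, 77-87 (1983)

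[HB] Heath-Brown, D. R.: The density of rational points on curves and surfaces. Ann. Math. 155, 553-595 (2002)

[Hil] Hilbert, D.: Mathematical problems. Bull. Amer. Math. Soc. 8, 437-479 (1902)

[HK] Hu, S., Kim, M.-S.: Infinite order linear differential equation satisfied by $p$-adic Hurwitz-type Euler zeta functions. arXiv:2008.07218

[IK] Iwaniec, H., Kowalski, E.: Analytic Number Theory. Providence: Amer. Math. Soc. 2004

[LR] Luo, W., Ramakrishnan, D.: Determination of modular forms by twists of critical L-values. Invent. math. 130, 371-398 (1997)

[MTT] Mazur, B., Tate, J., Teitelbaum, J.: On $p$-adic analogues of the conjectures of Birch and Swinnerton-Dyer. Invent. math. 84, 1-48 (1986)

[Ost] Ostrowski, A.: Über Dirichletsche Reihen und algebraische Differentialgleichungen. Math. Z. 8, 241-298 (1920)

[Roh] Rohrlich, D.: On L-functions of elliptic curves and cyclotomic towers. Invent. math. 75, 409-423 (1984)

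[Shi] Shimura, G.: On the periods of modular forms. Math. Ann. 229, 211-221 (1977)

[Sin] Sinnott, W.: On the $\mu$-invariant of the $\Gamma$-transform of a rational function. Invent. math. 75, 273-282 (1984)

[Sun] Sun, H.-S.: Borel's conjecture and the transcendence of the Iwasawa power series. Proc. Amer. Math. Soc. 138, 1955-1963 (2010)

[Vis] Višik, M.: Non-archimedean measures connected with Dirichlet series. Math. USSR Sbornik 28, 216-228 (1976)

[Vor] Voronin, S. M.: On the functional independence of Dirichlet L-functions (Russian). Acta Arith. 27, 493-503 (1975)

[Yos] Yoshikawa, S.: Independence of Hasse-Weil L-functions over rings of Dirichlet series. arXiv:2611.12541
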